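\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{corX}[thmX]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Maps}{\mathrm{Maps}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Db}{\mathrm{D}^b_{\mathrm{coh}}}
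\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\on}{\ \mathrm{on}\ }

\title{Noncommutative motives of singular schemes and cdh descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over a field of characteristic zero, every finitary $\A^1$-invariant localizing invariant satisfies cdh descent.
The same holds over a perfect field of characteristic $p$ after inverting $p$.
We deduce this from the fact that the noncommutative motive of any variety, however singular, lies in the thick subcategory generated by smooth projective varieties.
We also show that the descent theorem is false over $\Z$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parskip 0.2cm

\section{Introduction}

\subsection{}

Homotopy K-theory $\KH$ is obtained from a localizing invariant by forcing $\A^1$-invariance.
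Nothing in this recipe refers to proper morphisms, and yet $\KH$ satisfies cdh descent, by theorems of Haesemeyer \cite{Hae} and Cisinski \cite{Cis}.

Khan's proof \cite{Khan} shows that part of this statement is formal.
By his blow-up formula, every localizing invariant has descent for quasi-smooth blow-ups.
His criterion then leaves two properties to be checked: invariance under derived thickenings, and descent for closed coverings.
For $\KH$ he checks them using facts particular to K-theory, such as its description in terms of vector bundles.
Land and Tamme \cite{LT} prove cdh descent for all \emph{truncating} invariants, but to apply their theorem one must again supply invariance under derived thickenings.

One is left with the question of whether homotopy invariance alone implies cdh descent.
Our main result says that it does over a field.
Throughout, $k$ is a perfect field of exponential characteristic $p$, so that $p=1$ in characteristic zero.
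An invariant is \emph{finitary} if it commutes with filtered colimits, and qcqs means quasi-compact and quasi-separated.

\begin{thmX}\label{thm:descent}
Let $E$ be a finitary $\A^1$-invariant localizing invariant of $k$-linear stable $\infty$-categories, on whose values $p$ is invertible.
Then:
\begin{enumerate}[label={\em(\roman*)}]
\item $E$ satisfies cdh descent on qcqs algebraic spaces over $k$.
\item $E$ sends Milnor squares of commutative $k$-algebras to cartesian squares.
\item If $k$ has characteristic zero, then $E(X)\to E(X_\cl)$ is invertible for every qcqs derived algebraic space $X$ over $k$.
\end{enumerate}
\end{thmX}

For example, the theorem applies to $X\mapsto\KH(\bC\otimes_k\Perf(X))[1/p]$, where $\bC$ is any dg category over $k$.
When $\bC$ is the category of perfect modules over a connective algebra, or of perfect complexes on a scheme, this case follows from \cite{LT} or \cite{Khan}.
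Those results do not cover general $\bC$, such as periodic categories or singularity categories.

Combined with a theorem of Sosnilo \cite{Sos}, Theorem~\ref{thm:descent} also gives a statement that makes no mention of homotopy invariance.

\begin{corX}\label{cor:coefficients}
Let $E$ be any finitary localizing invariant of stable $\infty$-categories.
The conclusions of Theorem~\ref{thm:descent} hold for $E/n$ whenever the integer $n$ is invertible in $k$, and for $E[1/p]$ whenever $p>1$.
\end{corX}

\subsection{}

Let $\U$ be the universal invariant satisfying the hypotheses of Theorem~\ref{thm:descent}.
Its values are the $\A^1$-invariant noncommutative motives with $p$ inverted.
Call such a motive \emph{geometric} if it lies in the thick subcategory generated by the motives of smooth projective varieties.
Call it \emph{ind-geometric} if it lies in the localizing subcategory they generate.

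\begin{thmX}\label{thm:geometric}
\leavevmode
\begin{enumerate}[label={\em(\roman*)}]
\item The motive $\U(B)$ is ind-geometric for every commutative dg algebra $B$ over $k$.
So is $\U(X)$, for every qcqs algebraic space $X$ over $k$.
In characteristic zero, $X$ may be derived.
\item If $X$ is a quasi-separated algebraic space of finite type over $k$, then $\U(X)$ is geometric.
In particular it is compact and dualizable.
\end{enumerate}
\end{thmX}

For smooth varieties this is due to Tabuada and Van den Bergh \cite{TV}.
To our knowledge it is new for singular ones.

Theorem~\ref{thm:descent} follows from part (i).
Indeed, a map of ind-geometric motives is invertible once it becomes so under $\KH(Y\times-)[1/p]$ for all smooth projective $Y$.
Thus the known descent properties of $\KH$ pass to every $E$.
Note that we use the case of $\KH$ as input and do not reprove it.

The difficulty in Theorem~\ref{thm:geometric} is that one cannot compare a singular variety with its resolution before cdh descent is known.
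What one can do is pull back along a modification of a smooth \emph{ambient} variety, because this is split injective on motives.
We therefore present a ring by adjoining variables to kill cycles, in the manner of Tate \cite{Tate}, and remove the variables one at a time.
\begin{enumerate}[label=(\alph*)]
\item After adjoining an invertible element of degree two, a closed even variable becomes a coordinate on the ambient variety.
\item Two odd variables impose equations $f=g=0$.
After a modification of the ambient variety, one of $f$, $g$ locally divides the other, and this produces a closed odd variable.
\item A closed odd variable can be deleted (Proposition~\ref{prop:delete}).
\end{enumerate}
The process ends with a hypersurface, which a last modification makes monomial.

Step (c) is a form of homotopy invariance for torsors under the additive group, over a base on which they are not locally trivial.
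In characteristic zero we compactify the torsor, following Quillen's argument for G-theory \cite[\S7, Prop.~4.1]{Qui}.
His d\'evissage at infinity is unavailable, and we replace it by an explicit homotopy.

\subsection{}

The base field cannot be replaced by a regular ring.

\begin{thmX}\label{thm:failure}
Let $(O,\varpi)$ be either $\Z$ with a prime number, or a polynomial ring $k[\varpi]$ with its variable.
There is a finitary $\A^1$-invariant localizing invariant $E$ of $O$-linear stable $\infty$-categories for which $E(O/\varpi^2)\to E(O/\varpi)$ is not invertible.
In particular, $E$ does not satisfy cdh descent.
\end{thmX}

The example is elementary and may be known to experts.
We do not decide whether Theorem~\ref{thm:descent} holds in characteristic $p$ without inverting $p$, or whether part (iii) extends to noncommutative connective algebras.

\subsection{}

Section~\ref{sec:prelim} collects the facts about motives that we need.
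Section~\ref{sec:hyper} treats smooth varieties and hypersurfaces.
Section~\ref{sec:cells} carries out the induction described above.
The results stated in this introduction are deduced in Section~\ref{sec:cdh}.

\section{Preliminaries}\label{sec:prelim}

We use homological grading.
A dg algebra is \emph{commutative} if it is graded-commutative and its odd elements square to zero.
A \emph{variety} is a separated scheme of finite type over $k$.

\subsection{Localizing invariants}

For a commutative ring $O$, let $\Cat_O$ be the $\infty$-category of small idempotent complete $O$-linear stable $\infty$-categories.
A functor $E$ from $\Cat_O$ to a presentable stable $\infty$-category is \emph{localizing} if it sends short exact sequences to exact triangles.
It is \emph{$\A^1$-invariant} if $E(\bC)\to E(\bC\otimes_O O[\lambda])$ is invertible for every $\bC$.
We write $E(B)$, $E(X)$ and $E(X\on Z)$ for its values on perfect modules over a dg algebra $B$, perfect complexes on $X$, and perfect complexes supported on a closed subset $Z$.

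We use the following standard facts about a localizing invariant $E$.
\begin{enumerate}[label=(\alph*)]
\item For any $\bC\in\Cat_O$, the functor $E(\bC\otimes_O-)$ is again localizing.
\item An exact triangle $F'\to F\to F''$ of $O$-linear functors gives $E(F)\simeq E(F')+E(F'')$.
We refer to this as additivity.
\item $E$ satisfies Nisnevich descent on qcqs derived algebraic spaces.
For closed subsets $Z'\subset Z$ of a noetherian scheme $X$ there is an exact triangle
\[
E(X\on Z')\to E(X\on Z)\to E(X\smallsetminus Z'\on Z\smallsetminus Z').
\]
See \cite{TT} and \cite[\S5.1]{Khan}.
\end{enumerate}

If $E$ is $\A^1$-invariant, then evaluation at $\lambda=0$ and at $\lambda=1$ induce homotopic maps $E(B[\lambda])\to E(B)$, since both are inverse to the same equivalence.
This gives the following well-known lemma.

\begin{lem}\label{lem:graded}
Let $B=\bigoplus_{n\ge0}B_n$ be a dg $O$-algebra with an auxiliary grading by weights, preserved by the differential.
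If $E$ is $\A^1$-invariant, then $E(B_0)\to E(B)$ is invertible.
\end{lem}

\begin{proof}
The map $B\to B[\lambda]$ sending $b\in B_n$ to $\lambda^nb$ specializes to the identity at $\lambda=1$ and to the projection onto $B_0$ at $\lambda=0$.
\end{proof}

\subsection{Noncommutative motives}

Let $\U_\loc:\Cat_k\to\Mot_\loc$ be the universal finitary localizing invariant \cite{BGT,CT11,CT12,HSS}.
It is symmetric monoidal, the unit of $\Mot_\loc$ is compact, and the mapping spectrum $\Maps(\one,\U_\loc(\bC))$ is the nonconnective K-theory $\K(\bC)$.

We recall its $\A^1$-invariant version \cite{Tab}.
Let $\Delta^\bullet$ be the algebraic cosimplicial simplex and put $L=|\U_\loc(\Delta^\bullet)|$.
The usual simplicial homotopy shows that $L\otimes-$ kills the cofibre of $\one\to\U_\loc(\A^1)$.
The cofibre of $\one\to L$ lies in the localizing ideal generated by that object.
Hence $L$ and $L[1/p]$ are idempotent algebras.

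Let $\Mot$ be the category of $L[1/p]$-modules and set $\U=L[1/p]\otimes\U_\loc$.
Then $\U$ is symmetric monoidal, and every invariant as in Theorem~\ref{thm:descent} factors through $\U$ by a colimit-preserving functor.
The unit of $\Mot$ is compact and $\Maps(\one,\U(\bC))\simeq\KH(\bC)[1/p]$.
If $Y$ is a smooth projective variety, then $\Perf(Y)$ is dualizable and self-dual in $\Cat_k$.
So $\U(Y)$ is compact and dualizable, and
\begin{equation}\label{eq:maps}
\Maps(\U(Y),\U(\bC))\simeq\KH(\Perf(Y)\otimes_k\bC)[1/p]
\end{equation}
naturally in $\bC$.

Geometric and ind-geometric motives were defined in the introduction.
Geometric motives are compact and dualizable, and they are closed under tensor products.
An ind-geometric motive $M$ vanishes if $\Maps(\U(Y),M)=0$ for all smooth projective $Y$.

\begin{lem}\label{lem:laurent}
If $t$ is a variable of even degree, then $\U(k[t^{\pm1}])\simeq\one\oplus\one[1]$.
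\end{lem}

\begin{proof}
The kernel of $\Perf(k[t])\to\Perf(k[t^{\pm1}])$ is generated by the cone of $t$.
The endomorphism algebra of this cone is quasi-isomorphic to an exterior algebra on one generator.
By Lemma~\ref{lem:graded}, the localization triangle therefore has the form $\one\to\one\to\U(k[t^{\pm1}])$.
The first map is given by the cone of $t$, so it is $1-1=0$ by additivity.
\end{proof}

\subsection{Alterations}

A \emph{$p$-alteration} is a projective, surjective, generically finite morphism of integral varieties whose degree is a power of $p$.
For $p=1$ it is a projective birational morphism.

\begin{thm}[Hironaka \cite{Hir}, Temkin {\cite[Thm.~1.2.5]{Tem}}]\label{thm:alteration}
Let $W$ be an integral variety and $Z\subsetneq W$ a closed subset.
There is a $p$-alteration $W'\to W$ such that $W'$ is smooth and the preimage of $Z$ is the support of a simple normal crossings divisor.
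\end{thm}

\begin{lem}\label{lem:transfer}
Let $W=\Spec(P)$ be smooth and connected, and let $\pi:W'\to W$ be a $p$-alteration with $W'$ smooth.
Fix an open covering of $W'$, and let $B$ be a dg $P$-algebra.
Suppose that $\U(B\otimes^{\mathbf L}_PP')$ is geometric for every affine open $\Spec(P')\subset W'$ contained in a member of the covering.
Then $\U(B)$ is geometric.
\end{lem}

\begin{proof}
For a $P$-scheme $V$ of finite type put $F(V)=\U(\Perf(V)\otimes_P\Perf(B))$.
This is the value on $V$ of a localizing invariant on $\Cat_P$, so $F$ satisfies Zariski descent.
By Mayer--Vietoris and the hypothesis, $F(V')$ is geometric for every open $V'\subset W'$.

Let $V\subset W$ be an affine open on which the perfect complex $R\pi_*\sO_{W'}$ is represented by a bounded complex of finite free modules.
Since $V$ is regular, we have $P$-linear functors $\pi^*$ and $\pi_*$ between $\Perf(V)$ and $\Perf(\pi^{-1}V)$.
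By the projection formula and additivity, $\pi_*\pi^*$ acts on $F(V)$ as multiplication by the degree of $\pi$, which is invertible.
Thus $F(V)$ is a retract of $F(\pi^{-1}V)$, and so it is geometric.
Such opens $V$ cover $W$ and are closed under finite intersections.
Hence $F(W)=\U(B)$ is geometric.
\end{proof}

\section{Smooth varieties and hypersurfaces}\label{sec:hyper}

Proposition~\ref{prop:smooth} below is due to Tabuada and Van den Bergh \cite{TV}.
We include a proof because the same local argument handles non-reduced divisors.

\subsection{Motives with supports}

\begin{lem}\label{lem:supports}
Let $W$ be a smooth connected variety, and assume that $\U(S)$ is geometric for all smooth varieties $S$ of smaller dimension.
Let $H$ be either $W$ or an effective divisor on $W$ whose support has simple normal crossings.
Then $\U(H\on Z)$ is geometric for every closed subset $Z\subset H$ with $Z\neq W$.
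\end{lem}

\begin{proof}
First consider the model case, in which $M\subset\A^r$ is either $\A^r$ or the hypersurface defined by a nonconstant monomial.
We have $\U(M)\simeq\one$ by Lemma~\ref{lem:graded}.
For a nonempty subset $I\subset\{1,\ldots,r\}$, the open subscheme of $M$ where the coordinates indexed by $I$ are invertible has the form $\Gm^I\times M_I$.
Here $M_I$ is empty, an affine space, or a monomial hypersurface.
Its motive is geometric by Lemmas~\ref{lem:graded} and~\ref{lem:laurent}.
By Mayer--Vietoris, $\U(M\smallsetminus0)$ is geometric, and hence so is $\U(M\on0)$.

In general we use noetherian induction on $Z$, the empty case being trivial.
Let $\eta$ be a generic point of $Z$.
Choose a regular system of parameters $x_1,\ldots,x_r$ of $\sO_{W,\eta}$ such that $H$ is defined at $\eta$ by a monomial in the $x_i$, or by zero.
Since $k$ is perfect, $\eta$ has an affine neighbourhood $V$ with the following properties.
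The reduced scheme $S=Z\cap V$ is smooth, its ideal is generated by the regular sequence $x_1,\ldots,x_r$, and $H\cap V$ is the preimage of a model $M$ under $x:V\to\A^r$.

As $S$ is smooth and affine, the completion of $\sO(V)$ along $S$ is isomorphic to $\sO(S)[[x_1,\ldots,x_r]]$.
Therefore $H\cap V$ and $S\times M$ have isomorphic completions along $S$.
Completion does not change the category of perfect complexes supported on $S$ \cite[Thm.~2.6.3]{TT}.
Hence
\[
\U(H\cap V\on S)\simeq\U(S)\otimes\U(M\on0),
\]
which is geometric.
We conclude using the induction hypothesis and the exact triangle
\[
\U(H\on Z\smallsetminus V)\to\U(H\on Z)\to\U(H\cap V\on S).\qedhere
\]
\end{proof}

\subsection{Geometricity}

\begin{prop}\label{prop:smooth}
The motive of a smooth variety is geometric.
\end{prop}

\begin{proof}
We use induction on the dimension $n$.
Let $W$ be smooth and connected of dimension $n$.
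By Lemma~\ref{lem:supports} and localization, $\U(W)$ is geometric if and only if the motive of any given dense open of $W$ is.

Apply Theorem~\ref{thm:alteration} to a projective model of $W$.
We obtain a smooth projective variety $Y$ of dimension $n$, dense affine opens $Y^\circ\subset Y$ and $W^\circ\subset W$, and a finite free morphism $Y^\circ\to W^\circ$ whose rank is a power of $p$.
By the previous paragraph $\U(Y^\circ)$ is geometric.
Pullback and pushforward exhibit $\U(W^\circ)$ as a retract of it.
\end{proof}

\begin{prop}\label{prop:hyper}
Let $P$ be a smooth $k$-algebra which is a domain, and let $f\in P$ be nonzero.
Then $\U(P/f)$ is geometric.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:alteration} to the zero locus of $f$ in $\Spec(P)$.
On any nonempty affine open $\Spec(P')$ of the alteration, $f$ is a non-zero-divisor, so $P/f\otimes^{\mathbf L}_PP'\simeq P'/f$.
The motive of $P'/f$ is geometric by Proposition~\ref{prop:smooth} and Lemma~\ref{lem:supports} with $Z=H$.
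Now apply Lemma~\ref{lem:transfer}.
\end{proof}

\section{Cell algebras}\label{sec:cells}

\subsection{Periodic cell algebras}

From now on $t$ is a variable of degree $2$ with $dt=0$.

\begin{defn}
Let $P$ be a commutative $k$-algebra.
A \emph{periodic cell algebra} of length $n$ over $P$ is a commutative dg $P[t^{\pm1}]$-algebra
\[
B=P[t^{\pm1}][z_1,\ldots,z_n]
\]
which is freely generated by variables $z_i$ of degree $0$ or $1$, and satisfies $dz_i\in P[t^{\pm1}][z_1,\ldots,z_{i-1}]$ for all $i$.
We call the $z_i$ its \emph{cells}.
\end{defn}

Freeness means that even cells are polynomial variables and odd cells are exterior variables, in every characteristic.
The restriction on degrees is only a normalization, since a cell can be multiplied by a power of $t$.
We always regard $\Perf(B)$ as a $k$-linear category.

Order the monomials in the cells lexicographically, with the last cell the most significant.
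The differential strictly lowers this well-ordering.
It follows that $B$ is semi-free as a dg module over each subalgebra $P[t^{\pm1}][z_1,\ldots,z_i]$, $0\le i\le n$.
In particular, for a $P$-algebra $P'$, the derived base change $B\otimes^{\mathbf L}_PP'$ is the periodic cell algebra $B\otimes_PP'$.

\subsection{Deleting a closed odd cell}

\begin{prop}\label{prop:delete}
Let $B$ be a periodic cell algebra whose first cell $z_1$ is odd and satisfies $dz_1=0$.
Then $\U(B)$ is a retract of $\U(B/z_1B)$.
\end{prop}

Put $\xi=t^{-1}z_1$, a cycle of degree $-1$, and let $\Lambda=k[\xi]$ be the exterior algebra.
Let $\Lambda\langle y\rangle$ be the divided power algebra on a variable $y$ of degree $0$, with $d\gamma_i(y)=\xi\gamma_{i-1}(y)$.
The augmentation $\Lambda\langle y\rangle\to k$ is a quasi-isomorphism.
Since $B$ is semi-free over $\Lambda$, so is the map
\[
B\langle y\rangle:=B\otimes_\Lambda\Lambda\langle y\rangle\to B/z_1B.
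\]
It therefore suffices to construct a retraction of $\U(B)\to\U(B\langle y\rangle)$.

\subsubsection{Proof in positive characteristic}

For $e\ge0$, let $B_e\subset B\langle y\rangle$ be the span over $B$ of the elements $\gamma_i(y)$ with $i<p^e$.
This is a dg subalgebra.
We have $B_0=B$, and the union of the $B_e$ is $B\langle y\rangle$.

The algebra $B_{e+1}$ is free over $B_e$ on the $p$ central elements $\gamma_{jp^e}(y)$, $0\le j<p$.
Filtering by $j$ gives a filtration by dg $B_e$-bimodules with $p$ graded pieces, each isomorphic to $B_e$.
So restriction of scalars from $B_{e+1}$ to $B_e$ preserves perfect modules.
By additivity, extension followed by restriction acts on $\U(B_e)$ as multiplication by $p$.
Hence $\U(B_e)\to\U(B_{e+1})$ has a retraction $\rho_e$.

The composites $\rho_0\cdots\rho_{e-1}:\U(B_e)\to\U(B)$ are compatible up to homotopy with the transition maps.
They therefore extend to a map out of the sequential colimit of the $\U(B_e)$.
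This colimit is $\U(B\langle y\rangle)$ because $\U$ is finitary, and the resulting map is a retraction.
\qed

\subsubsection{Proof in characteristic zero}

Now $B\langle y\rangle=B[y]$ with $dy=\xi$.
We compactify this twisted affine line by forming
\[
C=B[s,x],\qquad ds=0,\qquad dx=\xi s,
\]
where $s$ and $x$ have degree $0$.
Give $s$ and $x$ weight $1$, and give $B$ weight $0$.
Let $\Perf^\gr(C)$ be the thick subcategory generated by the twists $C(i)$, $i\in\Z$, in the derived $\infty$-category of weight-graded dg $C$-modules.

The element $s$ is a central cycle, and $C[s^{-1}]=B[y][s^{\pm1}]$ with $y=x/s$.
Inverting $s$ and taking the weight zero part thus gives a short exact sequence
\begin{equation}\label{eq:sequence}
\bT\to\Perf^\gr(C)\xrightarrow{\ j\ }\Perf(B[y]),
\end{equation}
where $\bT$ is generated by the cones of the maps $s:C(i-1)\to C(i)$.

Restriction to the point at infinity is the functor
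\[
\Psi:\Perf^\gr(C)\to\Perf(B),\qquad \Psi(M)=\bigl(M\otimes^{\mathbf L}_CB[x^{\pm1}]\bigr)_0,
\]
where $s$ acts on $B[x^{\pm1}]$ by zero and the subscript denotes the weight zero part.
Let $\iota:\Perf(B)\to\Perf^\gr(C)$ be extension of scalars.
Then $\Psi\iota$ is the identity, and $j\iota$ is extension of scalars along $B\to B[y]$.

We claim that $\U(\Psi|_\bT)=0$.
Given this, \eqref{eq:sequence} shows that $\U(\Psi)\simeq\rho\circ\U(j)$ for some $\rho:\U(B[y])\to\U(B)$, and $\rho$ is the desired retraction.

To prove the claim, form the graded algebra $C[x^{-1}]$ and extend $d$ to it by the Leibniz rule.
Put $w=s/x$, so that $dw=-\xi w^2$.
Then $\xi w$ has degree $-1$ and weight $0$, and it is a cycle of square zero.
Let $\lambda$ be a variable of degree and weight zero.
The formula
\[
N=\bigl(C[x^{-1}][\lambda],\ d-\lambda\xi w\bigr)
\]
therefore defines a weight-graded dg module over $C[\lambda]$.
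Consider the functor $\Phi(M)=(M\otimes^{\mathbf L}_CN)_0$, which takes values in $B[\lambda]$-modules.

Multiplication by $s$ is injective on $N$.
Its cokernel is $B[x^{\pm1}][\lambda]$ with the differential induced from $B$, because both $dx$ and $w$ are divisible by $s$.
So $\Phi$ sends each generator of $\bT$ to a free $B[\lambda]$-module of rank one.
It therefore restricts to a functor
\[
\Phi:\bT\to\Perf(B[\lambda]).
\]
Let $\Phi_0,\Phi_1:\bT\to\Perf(B)$ be its specializations at $\lambda=0,1$.
By $\A^1$-invariance, $\U(\Phi_0)\simeq\U(\Phi_1)$.

The functor $\Phi_a$ is defined by the dg $C$-module $N_a=(C[x^{-1}],d-a\xi w)$.
For $m\in C[x^{-1}]$ we have $d(wm)=w(dm-\xi wm)$.
Hence there is a short exact sequence of weight-graded dg $C$-modules
\[
0\to N_1\xrightarrow{\ w\ }N_0\to B[x^{\pm1}]\to0.
\]
It induces an exact triangle of functors $\Phi_1\to\Phi_0\to\Psi|_\bT$.
By additivity, $\U(\Psi|_\bT)\simeq\U(\Phi_0)-\U(\Phi_1)\simeq0$.
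\qed

\subsection{Motives of cell algebras}

\begin{thm}\label{thm:cells}
Let $B$ be a periodic cell algebra over a smooth $k$-algebra $P$.
Then $\U(B)$ is geometric.
\end{thm}

\begin{proof}
We argue by induction on the length $n$, for all $P$ at once.
We may assume that $P$ is a domain.
If $n=0$, then $\U(B)=\U(P)\otimes\U(k[t^{\pm1}])$ is geometric by Proposition~\ref{prop:smooth} and Lemma~\ref{lem:laurent}.
So let $n\ge1$.

\emph{Case 1: $z_1$ is even.}
Then $dz_1=0$, since $P[t^{\pm1}]$ has no nonzero odd elements.
Thus $B$ is a periodic cell algebra of length $n-1$ over the smooth algebra $P[z_1]$, and the induction hypothesis applies.

In the remaining cases $z_1$ is odd, and we write $dz_1=f\in P$.

\emph{Case 2: $f=0$.}
The quotient $B/z_1B$ is a periodic cell algebra of length $n-1$ over $P$.
We conclude by Proposition~\ref{prop:delete} and the induction hypothesis.

\emph{Case 3: $f\ne0$ and $n=1$.}
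Then $B$ is quasi-isomorphic to $(P/f)\otimes_kk[t^{\pm1}]$.
Apply Proposition~\ref{prop:hyper} and Lemma~\ref{lem:laurent}.

\emph{Case 4: $f\neq0$, $n\ge2$, and $z_2$ is even.}
For degree reasons $dz_2=at^{-1}z_1$ with $a\in P$.
The equation $d^2z_2=0$ gives $af=0$, so $a=0$.
We may therefore interchange $z_1$ and $z_2$, which puts us in Case~1.

\emph{Case 5: $f\neq0$, $n\ge2$, and $z_2$ is odd.}
For degree reasons $dz_2=g\in P$.
Blow up the ideal $(f,g)$, and apply Theorem~\ref{thm:alteration} to the blow-up.
We obtain a $p$-alteration $W'\to\Spec(P)$, with $W'$ smooth and covered by two opens: on one $f$ divides $g$, and on the other $g$ divides $f$.
By Lemma~\ref{lem:transfer} we may replace $P$ by the ring of an affine open in either of them.
This does not change the length.

We may thus assume that $g=af$ or $f=ag$ for some $a\in P$.
In the first case, replace the cells $(z_1,z_2)$ by $(z_2-az_1,\,z_1)$.
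In the second, replace them by $(z_1-az_2,\,z_2)$.
The new pair generates the same subalgebra as the old one, and the differentials of both its members lie in $P$.
So $B$ is again presented as a periodic cell algebra of length $n$.
Its first cell is now odd and closed, and Case~2 applies.
\end{proof}

\section{Descent}\label{sec:cdh}

\subsection{Homotopy K-theory}

We use the following known properties of $\KH$.
\begin{enumerate}[label=(K\arabic*)]
\item It satisfies cdh descent on qcqs algebraic spaces \cite[Thm.~D]{Khan}.
\item It sends Milnor squares of rings to cartesian squares \cite{Wei}.
\item The map $\KH(X)\to\KH(X_\cl)$ is invertible for every qcqs derived algebraic space $X$ \cite[\S5.4]{Khan}.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:geometric}}

Call a commutative dg $k$-algebra \emph{finite cell} if it is freely generated by finitely many homogeneous variables of arbitrary degrees, ordered so that the differential of each involves only the earlier ones.
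If $B$ is finite cell, then $B\otimes_kk[t^{\pm1}]$ is a periodic cell algebra over $k$, after rescaling the variables by powers of $t$.
Its motive is $\U(B)\oplus\U(B)[1]$ by Lemma~\ref{lem:laurent}.
So $\U(B)$ is geometric by Theorem~\ref{thm:cells}.

Now let $B$ be any commutative dg $k$-algebra.
Choose a map to $B$, surjective on homology, from a free commutative algebra $F_0$ with zero differential.
Given $F_m\to B$, form $F_{m+1}\to B$ by freely adjoining a variable for each homogeneous cycle of $F_m$ whose image in $B$ is a boundary, with that cycle as its differential.
Then $F=\bigcup_mF_m\to B$ is a quasi-isomorphism, in any characteristic.
The differential of each variable involves only finitely many earlier ones, so $F$ is a filtered union of finite cell algebras.
Since $\U$ is finitary, $\U(B)$ is ind-geometric.

This covers all affine schemes.
In characteristic zero it covers all affine derived schemes, since these are modelled by connective commutative dg algebras.
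A qcqs derived algebraic space is built from affines by finitely many Nisnevich squares \cite[Thm.~3.4.2.1]{SAG}.
So (i) follows by Nisnevich descent.

For (ii), the same reduction allows us to take $X=\Spec(A)$ with $A=k[x_1,\ldots,x_m]/(f_1,\ldots,f_r)$.
Let $B$ be the Koszul complex of the $f_i$.
It is a finite cell algebra, so $\U(B)$ is geometric.
It is also the dg algebra of functions on the derived zero locus of the $f_i$.

The cofibre of $\U(B)\to\U(A)$ is ind-geometric by (i).
By \eqref{eq:maps} and (K3), the mapping spectrum from $\U(Y)$ to this cofibre vanishes for every smooth projective $Y$.
Hence the cofibre is zero, and $\U(A)\simeq\U(B)$ is geometric.
\qed

\subsection{Proof of Theorem~\ref{thm:descent}}

By the universal property we may take $E=\U$.
Nisnevich descent holds for every localizing invariant.

Let $Q$ be an abstract blow-up square of qcqs algebraic spaces over $k$, and let $M$ be the total cofibre of $\U(Q)$.
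By Theorem~\ref{thm:geometric}(i), $M$ is ind-geometric.
For a smooth projective variety $Y$, formula \eqref{eq:maps} identifies $\Maps(\U(Y),M)$ with the total cofibre of $\KH(Y\times Q)[1/p]$.
As $Y\times Q$ is again an abstract blow-up square, this vanishes by (K1).
Hence $M=0$, which proves (i).

The tensor product of a Milnor square of $k$-algebras with any $k$-algebra is a Milnor square.
So (K2), together with Zariski descent on $Y$, proves (ii) by the same argument.
For (iii), apply the argument to the cofibre of $\U(X)\to\U(X_\cl)$ and use (K3).
\qed

\subsection{Proof of Corollary~\ref{cor:coefficients}}

Sosnilo \cite{Sos} proves that for a finitary localizing invariant $E$, the invariant $E/n$ is $\A^1$-invariant on $\Z[1/n]$-linear categories.
He also proves that $E[1/p]$ is $\A^1$-invariant on $\mathbf F_p$-linear categories.
In both cases the restriction to $\Cat_k$ is finitary and localizing, and $p$ is invertible on its values.
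So Theorem~\ref{thm:descent} applies.
\qed

\subsection{Proof of Theorem~\ref{thm:failure}}

Put $R=O/\varpi^2$ and $\kappa=O/\varpi$, and let $\bC=\Db(R)$.
The functor
\[
E(-)=\KH(\bC\otimes_O-)
\]
is a finitary $\A^1$-invariant localizing invariant on $\Cat_O$.
We show that $\pi_0E(R)\to\pi_0E(\kappa)$ is not injective.

The category $\bC$ is $R$-linear.
As an $R$-algebra, $R\otimes^{\mathbf L}_OR$ is an exterior algebra on a cycle of degree $1$.
So Lemma~\ref{lem:graded}, applied to $\KH(\bC\otimes_R-)$, shows that $\KH(\bC)\to E(R)$ is invertible.

Next, $\bC\otimes_OO[\lambda_1,\ldots,\lambda_m]\simeq\Db(R[\lambda_1,\ldots,\lambda_m])$.
Indeed the natural functor is fully faithful, and the target is generated by $\kappa[\lambda_1,\ldots,\lambda_m]$.
By homotopy invariance of G-theory and d\'evissage \cite{Qui}, we get $\pi_0E(R)\simeq\Z$, generated by the class of the object $\kappa\in\bC$.

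The image of this class in $\pi_0E(\kappa)$ is the class of the image of $\kappa$ in $\bC\otimes_O\kappa$.
Since $\kappa$ is perfect over $O$, base change gives a fully faithful functor
\[
\bC\otimes_O\kappa\to\Db(R\otimes^{\mathbf L}_O\kappa).
\]
Model $R$ by the Koszul algebra $O[e]$ with $de=\varpi^2$, and model $\kappa$ by $O[e']$ with $de'=\varpi$.
The map $R\to\kappa$ is then given by $e\mapsto\varpi e'$.
After reduction modulo $\varpi$, our object becomes the $\kappa[e]$-module $\kappa[e']$, on which both the differential and $e$ act by zero.
It is therefore $\kappa\oplus\kappa[1]$.

As $\bC\otimes_O\kappa$ is idempotent complete, it contains the summand $\kappa$.
The class of our object is thus $[\kappa]-[\kappa]=0$.
Finally, every cdh sheaf inverts the nilpotent immersion $\Spec(\kappa)\to\Spec(R)$, so $E$ does not satisfy cdh descent.
\qed

\end{document}
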